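\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ad}{\operatorname{ad}}

\title{K\"ahler manifolds not connected to projective schemes\\ by flat deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
In every dimension $n\geq4$ there is a compact K\"ahler manifold such that no compact complex manifold with the same rational cohomology algebra has a projective, or even Moishezon, specialization. The bound on $n$ is optimal. In every dimension $n\geq5$ there is a simply connected compact K\"ahler manifold which cannot be joined to a projective scheme by any finite chain of flat deformations and specializations through compact K\"ahler spaces, whatever their singularities. Both results strengthen a theorem of Voisin.
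\end{abstract}

\section{Introduction}

By the work of Kodaira \cite{kodaira} and Lin \cite{lin}, compact K\"ahler manifolds of dimension at most $3$ have arbitrarily small projective deformations. Voisin \cite{v04} showed that this fails in all higher dimensions, for topological reasons, and that the failure can persist on every smooth bimeromorphic model \cite{v06}. Further examples are studied in \cite{oguiso}, \cite{wang}. These results concern families with smooth fibers. In \cite{v21}, Voisin allowed the projective fiber to be singular.

\begin{Defi}
Two compact complex spaces are \emph{linked} if they are fibers of the same proper flat holomorphic map over an irreducible base. A compact complex manifold has a projective (resp.\ Moishezon) \emph{specialization} if it is linked to a projective (resp.\ Moishezon) space.
\end{Defi}

Complex spaces may be reducible and non-reduced. We call a space K\"ahler if its reduction is, and Moishezon if all its irreducible components are.

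The main theorem of \cite{v21} provides compact K\"ahler manifolds with no projective specialization from dimension $5$ on. That paper also proves a version depending only on the homeomorphism type, and suggests that dimension $4$ should be possible. Our first result gives the whole range of dimensions, with a stronger conclusion.

\begin{theo}\label{theotop}
For every $n\geq4$ there is a compact K\"ahler manifold $Y$ of dimension $n$ such that no compact complex manifold with rational cohomology algebra isomorphic to $H^*(Y,\Q)$ has a Moishezon specialization.
\end{theo}

By the theorems of Kodaira and Lin, there is no such manifold for $n\leq3$.

Our second result concerns the irreducibility of the base. As pointed out in \cite{v21}, smooth fibers over different components of a connected base need not be homeomorphic \cite{leeoguiso}, so the cohomology algebra cannot be followed from one component to the next. Nevertheless, an obstruction exists.

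\begin{theo}\label{theomain}
For every $n\geq5$ there is a simply connected compact K\"ahler manifold $X$ of dimension $n$ with the following property. Let $W_0$ be an irreducible compact space bimeromorphic to $X$, and let $W_1,\ldots,W_r$ be compact K\"ahler spaces such that $W_{i-1}$ and $W_i$ are linked for all $i$. Then $W_r$ has an $n$-dimensional irreducible component of algebraic dimension $0$. In particular $W_r$ is not projective.
\end{theo}

The case $r=1$, $W_0=X$ already contains the main theorem of \cite{v21}. Nothing is assumed about the other fibers of the linking families. Since two points of a connected analytic space are joined by a finite chain of irreducible components, we get the following.

\begin{coro}\label{coroconn}
Let $\cX\to B$ be a proper flat holomorphic map with K\"ahler fibers over a connected analytic space. If one fiber is bimeromorphic to $X$, then no fiber is projective.
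\end{coro}

We have not been able to remove the K\"ahler assumption on the $W_i$, nor to decide whether Theorem \ref{theomain} holds for $n=4$; see Section \ref{secremarks}.

The method of \cite{v21} is to show that a projective specialization produces a polarizable Hodge structure on the cohomology algebra. This is done there under a semisimplicity assumption on automorphisms of the algebra, which forces the limit mixed Hodge structure to be pure. For Theorem \ref{theotop} we work with the mixed structure itself, and can then use the original examples of \cite{v04}. We also observe that Voisin's criterion needs no assumption at all.

\begin{theo}\label{theopol}
If a compact complex manifold $Z$ has a projective specialization, then the algebra $H^*(Z,\Q)$ carries a Hodge structure, together with a rational $(1,1)$-class satisfying the hard Lefschetz theorem and the Hodge--Riemann relations.
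\end{theo}

Theorem \ref{theopol} follows quickly from known results on limit Hodge structures \cite{steenbrink}, \cite{gna}, \cite{fujisawa}, \cite{cks}. The closely related problem of the Hodge decomposition on nearby fibers is treated by Chen \cite{chen} and Sano \cite{sano}.

Theorem \ref{theomain} needs a new example and a different method. The manifold $X$ is generically a $(\PP^1)^{n-4}$-bundle over a hyper-K\"ahler fourfold $M$ with no proper subvarieties of positive dimension. The characteristic classes of the bundle prevent $M$ from deforming, and they prevent $X$ from containing a proper subvariety which dominates $M$. We show that some irreducible component keeps this structure along the whole chain. The idea of obstructing deformations by second Chern classes of $\PP^1$-bundles comes from \cite{v06}. The use of automorphisms of Salem type comes from McMullen \cite{mcmullen} and Oguiso \cite{oguiso}. The bundles themselves are obtained from a sheaf constructed by Markman \cite{markman}.

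The examples are described in Section \ref{secex}. Theorem \ref{theomain} is proved in Section \ref{secmain}, and Theorems \ref{theotop} and \ref{theopol} in Section \ref{sectop}. Throughout, $D$ denotes a disc centered at $0$, and irreducible components carry their reduced structure.

\section{The examples}\label{secex}

\subsection{The fourfold $M$}

\begin{prop}\label{propM}
There are a hyper-K\"ahler fourfold $M$ of $K3^{[2]}$-type and an automorphism $\phi$ of $M$ with the following properties.

(i) The eigenvalues of $\phi^*$ on $H^2(M,\C)$ are simple. They are $1$, two real numbers $\lambda^{\pm1}$ with $\lambda>1$, and twenty numbers of modulus $1$ which are not roots of unity. The eigenvalue on $H^{2,0}(M)$ is one of these twenty.

(ii) Every proper closed analytic subset of $M$ is finite.

(iii) The group ${\rm Aut}(M)$ is torsion free.
\end{prop}

\begin{proof}
Let $(\Lambda,q)=U^{3}\oplus E_8(-1)^{2}\oplus\langle-2\rangle$ be the Beauville--Bogomolov lattice. Choose a primitive $h\in U$ with $q(h)=-4$, and put $V=h^\perp\subset\Lambda_\Q$. This space has signature $(3,19)$ and determinant $-2$ modulo squares.

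The elements of $\mathfrak{so}(V_\R)$ with simple nonzero eigenvalues, two real and twenty purely imaginary, form a nonempty open set. The generic characteristic polynomial on $\mathfrak{so}_{22}$ is irreducible, since the Weyl group is transitive on the weights. Hilbert sets are dense for the real topology, so our open set contains a rational $\xi$ with irreducible characteristic polynomial. Thus $K=\Q[\xi]$ is a field of degree $22$, with two real and ten complex places. Adjunction is an involution $*$ of $K$ with totally real fixed field $K_0=\Q[\xi^2]$.

The unit groups of $K$ and $K_0$ have ranks $11$ and $10$, so there is a unit $u$ of infinite order with $uu^*=1$. It is an isometry of $V$. Its non-real embeddings have modulus $1$, and by Kronecker's theorem its two real embeddings $\lambda^{\pm1}$ do not. Hence $\lambda$ is a simple eigenvalue, and the characteristic polynomial of $u$ is irreducible. The same holds for all nontrivial powers of $u$. Passing to a power, we may assume that $\lambda>1$ and that $u$, extended by $u(h)=h$, belongs to $O^+(\Lambda)$.

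Under $\xi$, the space $V_\R$ splits into a hyperbolic plane and ten definite planes, exactly one of which is positive. Let $\sigma$ be an eigenvector of $\xi$ in the complexification of the positive plane. By surjectivity of the period map \cite{huybrechts}, there is a marked manifold $M$ of $K3^{[2]}$-type with $H^{2,0}(M)=\C\sigma$. The subspace $V\cap\sigma^\perp$ is $K$-stable and proper, hence zero. So ${\rm NS}(M)=\mathbb{Z}h$ and the Hodge structure $V$ is irreducible. Its endomorphism algebra embeds in $\C$ through the action on $\sigma$ and contains $K$, so it equals $K$.

For $K3^{[2]}$-type, the walls of the K\"ahler cone inside the positive cone are orthogonal to integral $(1,1)$-classes of square $-2$ or $-10$ \cite{mongardi}, \cite{av}. There are none on $M$, so the two cones coincide. Elements of $O^+(\Lambda)$ are monodromy operators, and a monodromy Hodge isometry which takes a K\"ahler class to a K\"ahler class is induced by an automorphism \cite[Lemma 9.2, Theorem 1.3]{survey}. This gives $\phi$ with $\phi^*=u$, and proves (i).

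There is a K\"ahler class $\omega\in V_\R$. The class of a curve is $q$-dual to a multiple of $h$, and the class of a divisor is a multiple of $h$. Both would have $\omega$-degree zero, the latter by the Fujiki relation. So $M$ contains no curves and no divisors.

Suppose that $M$ contains an irreducible surface. A desingularization of it is K\"ahler of algebraic dimension $0$, and all its curves are contracted in $M$. Its minimal model $S$ is therefore a torus or a $K3$ surface, and maps to $M$. The pull-back $V\to H^2(S,\Q)$ is nonzero on $\omega$, hence injective. So $S$ is a $K3$ surface and this map is an isomorphism. The intersection form of $S$ is then $q(a\,\cdot,\cdot)$ for a self-adjoint Hodge endomorphism $a$, that is, for some $a\in K_0$. As $\det a=N_{K_0/\Q}(a)^2$, the space $V$ has the determinant of the $K3$ lattice, namely $-1$, modulo squares. This contradiction proves (ii).

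An automorphism of finite order fixes a K\"ahler class, which is not in $\R h$. It thus acts on $V$ by an element of $K$ having the eigenvalue $1$, that is, trivially. The reflection in $h$ does not preserve $\Lambda$, so the automorphism is trivial on $H^2(M,\Q)$. It is then the identity, by \cite[Proposition 10]{beauville} and \cite[Theorem 2.1]{ht}.
\end{proof}

\subsection{The manifold $X$}

For a holomorphic $\PP^1$-bundle $P$, let $\ad P$ be the rank $3$ bundle of vector fields along the fibers, and put $\delta(P)=c_2(\ad P)$, with rational coefficients. If $P$ has a section with normal bundle $N$, then $\delta(P)=-c_1(N)^2$.

We will often use the following fact. Removing a closed analytic subset of codimension at least $4$ from a complex manifold changes neither its fundamental group nor its cohomology in degrees $\leq4$.

Markman \cite{markman} constructs on $M\times M$ a twisted reflexive sheaf $\cE$ of rank $2$, locally free off the diagonal. The class $\delta(\PP(\cE))\in H^4(M\times M,\Q)$ is invariant under the diagonal action of the monodromy group. It is the parallel transport of the corresponding class for the sheaf with fibers ${\rm Ext}^1(I_\zeta,I_{\zeta'})$ on $S^{[2]}\times S^{[2]}$, where $S$ is a $K3$ surface.

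Recall that $M$ has no odd cohomology and that $H^4(M,\Q)={\rm Sym}^2H^2(M,\Q)$. By monodromy invariance, each of the three K\"unneth components of $\delta(\PP(\cE))$ is a multiple of the tensor $q^{-1}$.

The component in $H^2\otimes H^2$ is nonzero. Indeed, take smooth curves $C,C'\subset S$ with $C\cdot C'\neq0$ and distinct points $p,p'\notin C\cup C'$. Map $C\times C'$ to $S^{[2]}\times S^{[2]}$ by $(x,y)\mapsto(x+p,y+p')$. The pulled-back bundle has class $-[R{\rm Hom}(I_\zeta,I_{\zeta'})]$ in $K$-theory. Up to trivial bundles, this is the restriction of $-[\cO_{\Delta_S}^\vee]$. Hence $c_1=0$ and $c_2=C\cdot C'\neq0$.

For $j\geq1$ the fixed locus of $\phi^j$ is finite, by Proposition \ref{propM}. So $({\rm Id},\phi^j)^*\PP(\cE)$ is a $\PP^1$-bundle over the complement of a finite subset of $M$. Let $\delta_j\in H^4(M,\Q)$ be its class. Using $q$ to view $H^4(M,\Q)$ as the space of self-adjoint endomorphisms of $H^2(M,\Q)$, we get
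\begin{equation}\label{eqdelta}
\delta_j=a\,{\rm Id}+b\,\big((\phi^*)^j+(\phi^*)^{-j}\big),\qquad b\neq0,
\end{equation}
with $a,b$ independent of $j$.

\begin{lemm}\label{ledelta}
(i) The classes $\delta_j$ are pairwise distinct, and none has the form $-c^2$ with $c\in H^2(M,\Q)$.

(ii) If $\delta_1$ remains a Hodge class on a sufficiently small deformation $M'$ of $M$, then there is an isomorphism $M'\cong M$ inducing the identity on cohomology.
\end{lemm}

\begin{proof}
The numbers $\lambda^j+\lambda^{-j}$ are distinct, so the $\delta_j$ are distinct. The endomorphism (\ref{eqdelta}) has at least three distinct eigenvalues, whereas $-c^2$ has rank at most $1$. This gives (i).

In (ii), $H^{2,0}(M')$ is an isotropic eigenline of $\phi^*+(\phi^*)^{-1}$ close to $\C\sigma$. The eigenspace containing $\sigma$ is $\langle\sigma,\overline\sigma\rangle$, whose only isotropic lines are $\C\sigma$ and $\C\overline\sigma$. So $H^{2,0}(M')=\C\sigma$, and we conclude by the local Torelli theorem.
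\end{proof}

Fix $n\geq5$ and put $k=n-4$.

\begin{Defi}
A \emph{$\delta$-fibration} is a holomorphic map $f:Z\to M$ from a connected compact manifold which, over the complement of a finite set, is the fibered product of $\PP^1$-bundles $P_1,\ldots,P_k$ with $\delta(P_j)=\delta_j$. A \emph{$\delta$-variety} is an irreducible reduced compact space bimeromorphic to such a $Z$.
\end{Defi}

The morphism $\PP(\cE)\to M\times M$ is projective, because $\cO(2)\otimes\det\cE^{-1}$ is an untwisted relatively ample line bundle. Form the fibered product over $M$ of the spaces $({\rm Id},\phi^j)^*\PP(\cE)$, $1\leq j\leq k$. We define $X$ as a projective desingularization of the component dominating $M$, chosen to be an isomorphism over the smooth locus.

Then $X\to M$ is a $\delta$-fibration and a projective morphism, so $X$ is K\"ahler of dimension $n$. It is simply connected, since it has a simply connected dense Zariski open subset.

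\subsection{The manifold $Y$}

Let $n\geq4$ and $d=\lfloor n/2\rfloor$. Following \cite{v04}, take a $d$-dimensional complex torus $T$ with an endomorphism $\psi$ whose characteristic polynomial on $H^1(T,\Q)$ has Galois group $\mathfrak{S}_{2d}$. Let $T_1,\ldots,T_4\subset T\times T$ be $T\times0$, $0\times T$, the diagonal and the graph of $\psi$. They meet pairwise transversally in finitely many points. Blow up these points, and then the disjoint strict transforms of the $T_i$. We let $Y$ be the resulting K\"ahler manifold if $n$ is even, and its product with $\PP^1$ if $n$ is odd.

\begin{prop}\label{propY}
There are no mixed Hodge structures on the groups $H^j(Y,\Q)$ satisfying all of the following conditions:

(a) the cup-product is a morphism of mixed Hodge structures;

(b) the weight graded pieces are polarizable;

(c) the Hodge types $(p,q)$ of $H^j$ satisfy $\max(0,j-n)\leq p,q\leq\min(j,n)$.
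\end{prop}

\begin{proof}
We adapt to the mixed case the argument of Voisin and Deligne in \cite{v04}. Put $H=H^1(Y,\Q)=H^1(T\times T,\Q)$, and let $L_i$ be the kernel of $H\to H^1(T_i,\Q)$. The $L_i$ have dimension $2d$ and are pairwise complementary.

A basis of $H^2(Y)/\bigwedge^2H$ is given by the exceptional classes over the points, the exceptional classes $e_i$ over the $T_i$, and, if $n$ is odd, the class $\eta$ coming from $\PP^1$. Moreover
$$H^3(Y)/\textstyle\bigwedge^3H=\bigoplus_iH^1(T_i)\,e_i\oplus H\eta,$$
the last term being absent if $n$ is even. Consider multiplication by a class $x\in H^2(Y,\C)$, as a map $H_\C\to H^3(Y,\C)/\bigwedge^3H_\C$. Its kernel is zero if $\eta$ occurs in $x$. Otherwise it is the intersection of the $L_{i,\C}$ for which $e_i$ occurs in $x$. So the $L_{i,\C}$ are the only such kernels of dimension $2d$, and every automorphism of the graded algebra $H^*(Y,\C)$ permutes them.

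Suppose that the mixed Hodge structures exist. By (a), Deligne's bigrading defines an action of $(\C^*)^2$ by algebra automorphisms. This group is connected, so it preserves each $L_{i,\C}$. Thus the $L_i$ are mixed Hodge substructures.

Now $L_3$ and $L_4$ are the graphs of two isomorphisms $L_1\cong L_2$. Their quotient is an automorphism of the mixed Hodge structure $L_1$, conjugate to $\psi^*$. Its characteristic polynomial is irreducible, so $L_1$ is pure of some weight $w$, and so is $H=L_1\oplus L_2$.

If $n$ is even, $H^{2n}=\bigwedge^{4d}H$, and (c) gives $4dw=4d$. If $n$ is odd, $H^{2n}=\bigwedge^{4d}H\cdot H^2$, and (c) gives $0\leq4d+2-4dw\leq4$. In both cases $w=1$.

By (b) and (c), $L_1$ is then the $H^1$ of a $d$-dimensional abelian variety, on which the field $\Q[\psi]$ of degree $2d$ acts up to isogeny. Such a field contains a CM field. But $\Q[\psi]$ has no subfields other than $\Q$ and itself, and a CM field of degree $2d\geq4$ has a subfield of degree $d$. This is a contradiction.
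\end{proof}

\section{Proof of Theorem \ref{theomain}}\label{secmain}

\subsection{Preliminary results}

By Proposition \ref{propM}(ii), any holomorphic map from a connected Moishezon space to $M$ is constant. The fibers of a proper modification of a normal space are connected, and they are Moishezon by Hironaka's Chow lemma. Hence
\begin{equation}\label{eqmero}
\mbox{\it every meromorphic map from a normal space to $M$ is holomorphic.}
\end{equation}

\begin{lemm}\label{lebasic}
Let $f:Z\to M$ be a $\delta$-fibration.

(i) Every proper closed analytic subset of $Z$ has finite image in $M$. In particular $Z$ has algebraic dimension $0$.

(ii) If $Z'$ is a compact manifold bimeromorphic to $Z$, the induced map $Z'\to M$ is a $\delta$-fibration, isomorphic to $f$ over the complement of a finite set.

(iii) A dominant generically finite meromorphic map between irreducible reduced compact spaces is bimeromorphic as soon as its source or its target is a $\delta$-variety.
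\end{lemm}

\begin{proof}
(i) Let $M^0$ be the complement of a finite set over which the $P_j$ are defined. For $I\subset\{1,\ldots,k\}$, let $P_I$ be the fibered product of the $P_i$, $i\in I$. We show by induction on $|I|$ that proper closed analytic subsets of $P_I$ have discrete image in $M^0$. For $I=\emptyset$ this follows from the Remmert--Stein theorem and Proposition \ref{propM}(ii).

Otherwise, suppose that an irreducible $R\subsetneq P_I$ surjects onto $M^0$. By induction, each projection $R\to P_{I\setminus i}$ is surjective, hence generically finite. Again by induction, all these projections are finite and \'etale after we remove a discrete set from $M^0$. The spaces $P_{I\setminus i}$ are simply connected, so the projections are then isomorphisms. Since a morphism $(\PP^1)^m\to\PP^1$ depends on at most one variable, this forces $|I|\leq2$. Thus some $P_i$ has a section, or $P_i\cong P_j$ for some $i\neq j$. Both contradict Lemma \ref{ledelta}(i).

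It follows that $Z$ has no divisor through a general point, hence no nonconstant meromorphic function.

(ii) The map to $M$ is holomorphic by (\ref{eqmero}). By (i), the graph of $Z\dashrightarrow Z'$ is isomorphic to $Z$ over the complement of a finite set. So no proper analytic subset of the graph dominates $M$. This applies to the exceptional locus of its projection to $Z'$.

(iii) By (ii), we may assume that the map is a morphism of manifolds. Suppose that the target is $Z$. By (i) the map is finite \'etale over $f^{-1}(M^0)$ for a suitable $M^0$. This open set is simply connected, so the degree is $1$.

Suppose now that the map is $Z\to Z'$, of degree $m$. By the previous case, each component of $Z\times_{Z'}Z$ dominating $Z'$ is the graph of a bimeromorphic self-map of $Z$. These maps form a group $G$ of order $m$. For $\gamma\in G$, the map $f\circ\gamma$ is constant on the general fibers of $f$. So by (\ref{eqmero}), $G$ acts on $M$, and the action is trivial by Proposition \ref{propM}(iii). By (ii), $\gamma$ acts biregularly on a general fiber $(\PP^1)^k$, where it must have a fixed point. Its fixed locus therefore dominates $M$, and $\gamma={\rm Id}$ by (i).
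\end{proof}

Let $g:\cY\to N$ be a proper holomorphic map from a reduced space to a connected manifold. We write $T_g$ for the sheaf of relative vector fields. If $C$ is a connected Riemann surface and $N=M\times C$, we call $t\in C$ \emph{regular} for $g$ when the following holds: $g$ is a $(\PP^1)^k$-bundle near all but finitely many points of $M\times t$, and the factors of this bundle on $M\times t$ have classes $\delta_1,\ldots,\delta_k$.

\begin{lemm}\label{leregular}
(i) The set of points of $N$ near which $g$ is a $(\PP^1)^k$-bundle is either empty or the complement of a proper closed analytic subset $A$.

(ii) Let $N=M\times C$. If one point of $C$ is regular, then so are all points outside a discrete set.
\end{lemm}

\begin{proof}
Assume that the set in (i) is nonempty. Let $A$ be the union of the image of the non-smooth locus of $g$ and of the supports of the sheaves $R^ig_*T_g$, $i>0$. This is a closed analytic subset disjoint from that set. Over the connected manifold $N\setminus A$, the map $g$ is a proper submersion with infinitesimally rigid fibers. It is therefore a fiber bundle. This proves (i).

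In (ii), each component of $A$ is either a slice $M\times t$ or has dimension at most $1$, by Proposition \ref{propM}(ii). The slices correspond to a discrete subset of $C$. For a disc $D'$ avoiding this subset, $(M\times D')\setminus A$ is simply connected and has the same $H^4$ as $M$. So the classes of the factors are locally constant in $t$.
\end{proof}

\subsection{Smoothings}

The first step is to show that a $\delta$-variety survives in any smoothing. No assumption is made on the other components of the central fiber.

\begin{prop}\label{propsmoothing}
Let $\pi:\cX\to D$ be a proper holomorphic map from a manifold, with connected fibers, smooth over $D\setminus0$. Assume that $\cX_0$ has a smooth component $Z$ of multiplicity one which is a $\delta$-variety. Then $\cX_t$ admits a $\delta$-fibration for all small $t\neq0$.
\end{prop}

\begin{proof}
By Lemma \ref{lebasic}, there are a $\delta$-fibration $f:Z\to M$ and a nonempty finite set $\Sigma\subset M$ outside of which $f$ is a bundle and $Z$ meets no other component of $\cX_0$. Choose disjoint coordinate balls $\{|z|<4\}$ centered at the points of $\Sigma$. Let $M_r$ be the complement in $M$ of the balls $\{|z|<r\}$.

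\smallskip
{\it Step 1: deforming the fibers.} A fiber of $f$ over $M\setminus\Sigma$ has $H^1(\cO)=0$. Its normal bundle in $\cX$ is an extension of trivial bundles, hence is trivial. By Kodaira's theorem \cite{kodstab}, the Douady space of $\cX$ is smooth of dimension $5$ along $M\setminus\Sigma$, and the universal family maps to $\cX$ by a local isomorphism there. This map is injective over the compact set $M_1$, hence over a neighborhood $\mathcal{N}$ of it.

We obtain an open set $\mathcal{U}\subset\cX$ and a $(\PP^1)^k$-bundle $g:\mathcal{U}\to\mathcal{N}$ extending $f$. The map $\pi$ factors through a submersion $\mathcal{N}\to D$. Choose a smooth family of embeddings $\iota_t:M_1\to\mathcal{N}_t$, with $\iota_0$ the inclusion. They induce complex structures $J_t$ on $M_1$ which converge to the given one as $t\to0$. Put $f_t=\iota_t^{-1}\circ g$.

\smallskip
{\it Step 2: filling in the base.} We use the following theorem of Hamilton \cite{hamilton}. Consider a compact domain with smooth boundary in a complex manifold. Assume that $H^1$ of its tangent bundle vanishes and that its Levi form nowhere has exactly one negative eigenvalue. Then every nearby complex structure on the domain is induced by an embedding close to the inclusion.

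This applies to the shells $\{1\leq|z|\leq3\}\subset\C^4$. For small $t$ it gives $J_t$-holomorphic maps $z_t$ from the shells to $\C^4$, close to $z$. Let $\chi$ be a cut-off function equal to $0$ for $|z|\leq5/4$ and to $1$ for $|z|\geq3/2$. Then $w=\chi z_t+(1-\chi)z$ embeds $\{|z|\leq3\}$ in $\C^4$.

Use $w$ as a holomorphic chart on each ball $\{|z|<3\}$, and $J_t$ on $M_{3/2}$. This defines a complex structure on $M$ close to the original one. By Kuranishi's theorem, the resulting manifold $M'$ is a small deformation of $M$. The map $f_t$ is holomorphic over the interior of $M_{3/2}\subset M'$.

\smallskip
{\it Step 3: extending $f_t$.} The argument is that of Kohn and Rossi \cite{kohnrossi}. Let $\Omega$ be a connected component of $\cX_t\setminus f_t^{-1}(M_2)$. It is the union of a compact set and of some of the connected collars $f_t^{-1}\{3/2<|z|<2\}$. At least one collar occurs, since $\cX_t$ is connected.

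On the collars, the exhausting function $-\log(4-|z|^2)\circ f_t$ has a Levi form with four positive eigenvalues. By the Andreotti--Grauert theorem \cite{ag}, $H^j(\Omega,K_\Omega)$ is finite dimensional for $j\geq n-3$. By Serre duality, so is $H^1_c(\Omega,\cO)$. The obstruction to extending a holomorphic function from the union of the collars to $\Omega$ lies in this space. So the functions which extend form a subspace of finite codimension.

Let $v$ be equal to a coordinate $w_i\circ f_t$ on one collar of $\Omega$, and to $0$ on the others. There is a polynomial $p\neq0$ with $p(0)=0$ such that $p(v)$ and $vp(v)$ extend to holomorphic functions $v_1,v_2$ on $\Omega$. The function $v_1$ is not identically zero and vanishes on the other collars, so there are no other collars. The meromorphic function $v_2/v_1$ extends $v$ and satisfies $p(v_2/v_1)=v_1$. It is thus locally bounded, hence holomorphic.

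So $w\circ f_t$ extends to $\Omega$. By the maximum principle, the extension takes its values in $w(\{|z|<3\})$. We obtain a holomorphic map $f_t:\cX_t\to M'$, which is still a $(\PP^1)^k$-bundle over $M_3$.

\smallskip
{\it Step 4: identifying $M'$.} The analytic set $A\subset M'$ of Lemma \ref{leregular}(i) is compact and contained in the balls, hence finite. As $M'\setminus A$ is simply connected, $f_t$ is there a fibered product of $\PP^1$-bundles $P'_j$. Over $M_3$ these are deformations of the $P_j$, so $\delta(P'_j)=\delta_j$.

The reflexive hull of $f_{t*}T_{f_t}$ restricts to $\bigoplus\ad P'_j$ outside $A$, and the projectors extend across $A$. Hence $\delta_1$ is the second Chern class of a coherent sheaf on the K\"ahler manifold $M'$, and is a Hodge class. By Lemma \ref{ledelta}(ii), $M'\cong M$ and $f_t$ is a $\delta$-fibration.
\end{proof}

\subsection{Analytic continuation}

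The fibers of a linking family need not be K\"ahler, so we cannot use compactness of cycle spaces to move along the base. We use instead the foliation defined by the symplectic form.

Let $\pi:\cX\to C$ be a proper holomorphic map with connected fibers, from a manifold of dimension $n+1$ onto a connected noncompact Riemann surface. Let $\cC$ be the Barlet space \cite{barlet} of compact $n$-cycles of $\cX\times M$.

Suppose that $\cX_t$ is a smooth fiber with a $\delta$-fibration $f$, of graph $\Gamma$. The cycles close to $\Gamma$ are graphs of maps $\cX_{t'}\to M$, so $\cC$ maps to $C$ near $\Gamma$. We have $H^0(\cX_t,f^*T_M)=H^0(M,T_M)=0$ by Hartogs' theorem. Therefore
\begin{equation}\label{eqrigid}
\mbox{\it $\Gamma$ is isolated in its fiber of $\cC\to C$, and $\dim_\Gamma\cC\leq1$.}
\end{equation}

\begin{prop}\label{propcont}
Assume that $\cX_t$ admits a $\delta$-fibration for all $t$ in a nonempty open subset of $C$. Then there is an open set $C^0\subset C$ with discrete complement, over which $\pi$ is smooth, with the following property. For every simply connected domain $O\subset C^0$, there is a holomorphic map $F:\pi^{-1}(O)\to M$ whose restriction $F_t$ to $\cX_t$ is a $\delta$-fibration for all $t$ outside a discrete subset of $O$.
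\end{prop}

\begin{proof}
There are uncountably many graphs $\Gamma$ as above, and $\cC$ is second countable. By (\ref{eqrigid}), $\cC\to C$ is a local isomorphism at one of them. This gives a holomorphic map $F$ to $M$ over a small disc of $C$, and the map $(F,\pi)$ has a regular point.

On a manifold with a $\delta$-fibration $f$, there are no nonzero holomorphic $1$-forms, and the holomorphic $2$-forms are the multiples of $f^*\sigma$. So the torsion free sheaf $\pi_*\Omega^2_\cX$ has rank at most $1$. It has the local section $F^*\sigma$, so it is a line bundle, necessarily trivial. Let $s\in H^0(\cX,\Omega^2_\cX)$ be a generator.

Over the small disc, $F^*\sigma$ is the product of $s$ by a nonzero function of $t$. By the identity theorem, $s^3=0$, and the kernel of $s$ defines a foliation of codimension $4$ on the dense Zariski open set
$$\cX'=\{s^2\wedge d\pi\neq0\}.$$
This foliation is transverse to the fibers of $\pi$. The map $F$ and all its analytic continuations are constant along the leaves. Let $C^0$ be the set of regular values $t$ of $\pi$ such that $\cX_t$ meets $\cX'$. Its complement is discrete.

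Suppose that $F$ is defined over a coordinate disc $O$, and let $t_0\in\partial O\cap C^0$. We claim that $F$ extends to a neighborhood of $\cX_{t_0}$. Near a point of $\cX_{t_0}\cap\cX'$, choose product coordinates $(z,y,t)$ in which the leaves are $\{z={\rm const}\}$. For $t\in O$, the map $F$ is a function of $z$ alone, so it extends to the whole chart. These extensions agree near $\cX_{t_0}\cap\cX'$ by the identity theorem.

Near any other point of $\cX_{t_0}$, choose coordinates $(y_1,y',t)$, with the point at $(0,0,t_0)$, such that the circle $\{|y_1|=r,\ y'=0,\ t=t_0\}$ lies in $\cX'$. For small $\epsilon$, the map $F$ is then defined on the part of the polydisc
$$\{|y_1|<r+\epsilon,\ |y'|<\epsilon,\ |t-t_0|<\epsilon\}$$
where $|y_1|>r-\epsilon$ or $t\in O$. This is a Hartogs figure, whose envelope of holomorphy is the polydisc. By Ivashkovich's theorem \cite{ivashkovich}, maps to a compact K\"ahler manifold extend meromorphically to the envelope of holomorphy. The extension is holomorphic by (\ref{eqmero}), and the claim follows.

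Consequently $F$ continues along every path in $C^0$, and is defined over the universal cover of $C^0$. We conclude by applying Lemma \ref{leregular}(ii) on this cover.
\end{proof}

\subsection{Specializations}

We next show that the $\PP^1$-bundles cannot degenerate over the general point of $M$.

\begin{prop}\label{propspec}
Let $\cY$ be irreducible and reduced, and let $g:\cY\to M\times D$ be a proper map having a regular point. Let $\cY'$ be a normal space, proper over $D$ and bimeromorphic to $\cY$ over $D$. Then some component of $\cY'_0$ is a $\delta$-variety.
\end{prop}

\begin{proof}
By Lemma \ref{leregular}, we may shrink $D$ so that all $t\neq0$ are regular. We denote by $U$ the complement in $M\times D$ of a sufficiently large analytic subset of dimension at most $1$, and put $U^*=U\setminus(M\times0)$. Over $U^*$, the map $g$ is a $(\PP^1)^k$-bundle. The monodromy does not permute its factors $P_j$, because the $\delta_j$ are distinct. The sheaf $\cA=g_*T_g$ is a torsion free coherent sheaf of Lie algebras, equal to $\bigoplus\ad P_j$ on $U^*$.

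The projectors $e_j$ of this decomposition are meromorphic on $M\times D$. To see this, consider the coherent sheaf of endomorphisms of $\cA$ commuting with the adjoint action. On $U^*$ it equals $\bigoplus\cO e_j$. Near any point of $M\times D$ it has a section $s=\sum s_je_j$ for which the functions $s_j$ are distinct. The $s_j$ are roots of a monic polynomial with holomorphic coefficients, so they extend holomorphically. We then have
$$e_j=\prod_{i\neq j}\frac{s-s_i}{s_j-s_i}.$$

Thus $\cA_j=\ker(1-e_j)\subset\cA$ is a coherent ideal extending $\ad P_j$. It is locally free outside an analytic subset of codimension at least $2$. Such a subset of $M\times D$ has dimension at most $1$, so we may assume that $\cA_j$ is locally free on $U$. Restricting to a slice $t\neq0$ gives $c_1(\cA_j)=0$ and $c_2(\cA_j)=\delta_j$ in the rational cohomology of $U$. The same equalities therefore hold for the restriction $A_j$ of $\cA_j$ to the slice $t=0$ of $U$.

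The Killing form $\kappa:\cA_j\to\cA_j^*$ is invertible on $U^*$. Choose integers $l,l'$ such that $\beta=t^l\kappa$ and $\beta'=t^{l'}\kappa^{-1}$ are holomorphic on $U$, with nonzero restrictions $\beta_0,\beta_0'$ to $t=0$. Then $\beta\beta'=t^{l+l'}$, so $l+l'\geq0$. We claim that $l+l'=0$.

Otherwise $\beta_0\beta_0'=0$. After removing a discrete set, the symmetric maps $\beta_0,\beta_0'$ have constant rank, equal to $1$ or $2$, on a simply connected base. There are two cases.

Suppose that $\beta_0$ has rank $2$. Then $A_j/\ker\beta_0$ has a nondegenerate quadratic form, and its isotropic lines split it as $L\oplus L^{-1}$. Hence $c_1(\ker\beta_0)=0$ and $\delta_j=-c_1(L)^2$. If $\beta_0'$ has rank $2$, the same argument applies to $A_j^*$.

Suppose that both have rank $1$. Then ${\rm Im}\,\beta_0'\subset\ker\beta_0\subset A_j$ is a complete flag whose first and last quotients are self-dual. All three quotients have $c_1=0$ rationally, so $\delta_j=0$.

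Both cases contradict Lemma \ref{ledelta}(i), which proves the claim. So $\beta'$ is nondegenerate on $U$. It defines a smooth conic bundle in the space $\PP(\cA_j)$ of rank one quotients of $\cA_j$. This conic bundle extends $P_j$ to $U$.

The evaluation maps $g^*\cA_j\to T_g$ have generic rank one. They define a bimeromorphic map from $\cY$ onto a closed subspace $\mathcal{P}$ of the fibered product of the $\PP(\cA_j)$ over $M\times D$. Over $U$, the space $\mathcal{P}$ is the fibered product of the conic bundles. Hence $\mathcal{P}_0$ has a unique component $Z$ dominating $M$, and $Z$ is a $\delta$-variety.

By (\ref{eqmero}), $\cY'$ maps holomorphically onto $M\times D$. So some component $Z'$ of $\cY'_0$ dominates $M$. As $\cY'$ is normal, the map $\cY'\dashrightarrow\mathcal{P}$ is defined at the general point of $Z'$. The image of $Z'$ dominates $M$, so it equals $Z$ by Lemma \ref{lebasic}(i). Both spaces have dimension $n$, and Lemma \ref{lebasic}(iii) shows that $Z'$ is a $\delta$-variety.
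\end{proof}

\subsection{Linked spaces}\label{seclinked}

Theorem \ref{theomain} follows by induction on $r$ from Lemma \ref{lebasic}(i) and the next statement.

\begin{theo}\label{theolink}
Let $W,W'$ be linked compact spaces, with $W'$ K\"ahler. If $W$ has dimension $n$ and one of its components is a $\delta$-variety, then the same is true of $W'$.
\end{theo}

\begin{proof}
Any two points of an irreducible analytic space lie in the image of a holomorphic disc: desingularize, join two preimages by a real analytic arc, and complexify the arc. So we may assume that the base is $D$, with $W$ over $0$ and $W'$ over $b$. We may also assume that the family extends to a larger disc.

By flatness, every component of the total space surjects onto $D$. It follows that all fibers have dimension $n$. Let $\cW$ be a component containing the given $\delta$-variety. It has dimension $n+1$, and the components of $\cW_b$ are components of $W'$.

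Normalize $\cW$ and choose a divisor over the given $\delta$-variety. Let $m$ be its multiplicity in the fiber. Make the base change $t\mapsto t^m$, normalize again, choose a connected component, and take the Stein factorization. We obtain a normal space $\cW'$, finite over $\cW$, and a proper map $\cW'\to C$ with connected fibers, where $C$ is a connected Riemann surface finite over $D$. Some fiber $\cW'_{c_0}$ has a component of multiplicity one which is finite over the given $\delta$-variety. By Lemma \ref{lebasic}(iii), this component is a $\delta$-variety.

Choose $c\in C$ over $b$. Let $\cX\to\cW'$ be a projective desingularization such that $\cX_{c_0}$ and $\cX_c$ have simple normal crossing supports. Proposition \ref{propsmoothing} applies at $c_0$, so Proposition \ref{propcont} applies to $\cX\to C$. Take for $O$ a small sector with vertex $c$. We get a sequence $t_i\to c$ and $\delta$-fibrations $F_{t_i}$ whose graphs $\Gamma_i$ are all homologous in the product with $M$ of a small neighborhood of $\cX_c$.

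\smallskip
{\it The volumes of the $\Gamma_i$ are bounded.} Here volumes are computed with a fixed Hermitian metric. A K\"ahler class of $\cW_b$ extends to a real cohomology class on a neighborhood of $\cW_b$. Add a large multiple of its pull-back to the class of a line bundle on $\cX$ which is relatively ample over $\cW$. This gives a real class near $\cX_c$ which is K\"ahler on every component $E_j$ of $\cX_c$. Adding a K\"ahler class of $M$, we get a class $\alpha$ which is K\"ahler on every $E_j\times M$. The number $\int_{\Gamma_i}\alpha^n$ does not depend on $i$.

If the volumes were unbounded, a subsequence of $[\Gamma_i]/{\rm vol}(\Gamma_i)$ would converge to a nonzero closed positive current $R$ of bidimension $(n,n)$. This current is supported on $\cX_c\times M$ and satisfies $\langle R,\alpha^n\rangle=0$. By the Skoda--El Mir theorem and the support theorem \cite[Chapter III]{demailly}, we can write $R=\sum R_j$, where $R_j$ is a closed positive current on the manifold $E_j\times M$. Since $\alpha$ is K\"ahler there, $\langle R_j,\alpha^n\rangle>0$ unless $R_j=0$. This is a contradiction.

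\smallskip
By Bishop's compactness theorem (see \cite{fujiki}), a subsequence of the $\Gamma_i$ converges in $\cC$. Some local branch of $\cC$ at the limit contains infinitely many $\Gamma_i$, and it is a curve by (\ref{eqrigid}). Normalize this branch by a disc $D'$, and let $\cY\subset D'\times\cX\times M$ be the support of the corresponding family of cycles.

Near the parameter of any $\Gamma_i$, the cycles are graphs of maps from fibers of $\cX\to C$ to $M$. It follows that $\cY$ is irreducible, that there is a nonconstant map $D'\to C$ sending $0$ to $c$, and that $\cY\to D'\times_C\cX$ is bimeromorphic. Moreover the parameter of $\Gamma_i$ is a regular point for $\cY\to M\times D'$.

We apply Proposition \ref{propspec} to the normalization $\cY'$ of $D'\times_C\cW'$. Some component of $\cY'_0$ is a $\delta$-variety, and it is finite over a component of $\cW_b$. The latter is a $\delta$-variety by Lemma \ref{lebasic}(iii).
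\end{proof}

\section{Topological statements and further remarks}\label{sectop}

\subsection{Proof of Theorems \ref{theotop} and \ref{theopol}}

A proper map $\cX\to D$ is \emph{semistable} if $\cX$ is smooth, the map is smooth over $D\setminus0$, and $\cX_0$ is a reduced divisor with simple normal crossings.

\begin{lemm}\label{lesemistable}
Let $Z$ be a connected compact complex manifold with a projective (resp.\ Moishezon) specialization. Then there is a semistable family $\cX\to D$ whose smooth fibers are diffeomorphic to $Z$ and whose central fiber is projective (resp.\ has projective components).
\end{lemm}

\begin{proof}
As in Section \ref{seclinked}, we reduce to a family $\cW$ over a disc. Outside a discrete set its fibers are smooth and diffeomorphic to $Z$. Shrink the disc around the point $0$ corresponding to the projective or Moishezon fiber. Semistable reduction \cite{kkms} is obtained by a finite base change and a projective modification of the central fiber. This settles the projective case.

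In the Moishezon case, recall that an irreducible Moishezon space becomes projective after blowing up a suitable nonzero ideal \cite{moishezon}. Apply this to the components of $\cW_0$, then to the components of the zero loci of the chosen ideals, and so on. We obtain finitely many subvarieties $R_i\subset\cW_0$ and ideals $I_i\subset\cO_{R_i}$, with projective blow-ups $\widetilde R_i$. Before performing the semistable reduction, blow up the preimages of all the $I_i$ in $\cO_\cW$.

Let $E$ be a component of the resulting central fiber. Its image in $\cW_0$ lies in some $R_i$ without lying in the zero locus of $I_i$. The pull-back of $I_i$ to $E$ is then invertible. So the projective morphism $E\to R_i$ factors through $\widetilde R_i$, and $E$ is projective.
\end{proof}

For a semistable family of relative dimension $n$, let $H^*_{\rm lim}\cong H^*(\cX_t,\Q)$ be the limit cohomology algebra. Let $N$ be the logarithm of the monodromy, with the usual sign convention. We use the following results, which involve only the central fiber. Part (i) is due to Steenbrink \cite{steenbrink}, and to Fujisawa \cite[Sections 5 and 6]{fujisawa} for the product; see also \cite[Section 2]{chen}. Part (ii) is the main result of \cite{fujisawa}, which builds on \cite{gna}.

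\begin{theo}\label{theolimit}
(i) Assume that the components of $\cX_0$ are K\"ahler. Then $H^j_{\rm lim}$ carries a mixed Hodge structure $(W,F)$, whose Hodge types satisfy $\max(0,j-n)\leq p,q\leq\min(j,n)$. Its weight graded pieces are subquotients of sums of Tate twists of the cohomology groups of intersections of components of $\cX_0$. The cup-product is a morphism of mixed Hodge structures.

(ii) Assume that $\cX_0$ is projective. An ample class on $\cX_0$ defines a rational class $\ell\in F^1H^2_{\rm lim}$ with $N\ell=0$, which satisfies the hard Lefschetz theorem. On the primitive part of $H^j_{\rm lim}$, the mixed Hodge structure is polarized, in the sense of \cite{cks}, by $N$ and the form $(-1)^{j(j-1)/2}\int\ell^{n-j}xy$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{theotop}]
Suppose that $H^*(Z,\Q)\cong H^*(Y,\Q)$ and that $Z$ has a Moishezon specialization. Then $Z$ is connected of dimension $n$. Apply Theorem \ref{theolimit}(i) to the family given by Lemma \ref{lesemistable}. The intersections of components of its central fiber are projective, so the weight graded pieces are polarizable. This contradicts Proposition \ref{propY}.
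\end{proof}

\begin{proof}[Proof of Theorem \ref{theopol}]
Take the family given by Lemma \ref{lesemistable}, and put $F_y=\exp(\sqrt{-1}\,yN)F$. A polarized mixed Hodge structure defines a nilpotent orbit \cite{cks}. So by Theorem \ref{theolimit}(ii), for $y\gg0$ the filtration $F_y$ is a polarized pure Hodge structure of weight $j$ on the primitive part of $H^j_{\rm lim}$.

The Lefschetz decomposition is compatible with $F$ and $N$, hence with $F_y$. Thus $F_y$ defines a Hodge structure of weight $j$ on each $H^j_{\rm lim}$. The rational class $\ell$ lies in $F^1_y$, so it has type $(1,1)$.

Finally, the monodromy is an algebra automorphism, so $N$ is a derivation and $\exp(\sqrt{-1}\,yN)$ is an algebra automorphism. Therefore $F_y$ is compatible with the cup-product, as $F$ is.
\end{proof}

\subsection{Further remarks}\label{secremarks}

The K\"ahler assumption in Theorem \ref{theolink} was used only to bound the volumes of the graphs $\Gamma_i$. Without it, our argument does not exclude an essential singularity of the map to $M$ along the special fiber.

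\begin{question}
Do Theorem \ref{theomain} and Corollary \ref{coroconn} hold for arbitrary compact complex spaces in place of K\"ahler ones?
\end{question}

Theorem \ref{theotop} gives the optimal dimension over an irreducible base. For chains, dimension $4$ is the only case left undecided by Theorem \ref{theomain} and the results of Kodaira and Lin.

\begin{question}
Can every compact K\"ahler fourfold be joined to a projective scheme by a finite chain of linked compact K\"ahler spaces?
\end{question}

\end{document}
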